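\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Problem}[Prop]{Problem}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\pf{\noindent{\bf Proof. }}
\def\done{\hfill$\blacksquare$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{Finite asymptotic dimension via conical bicombings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every metric space of bounded geometry with a conical geodesic bicombing has finite asymptotic dimension. The space need not be proper, uniquely geodesic, or cocompact. First we construct random maps that hardly increase distances and collapse every large configuration of points of a given size. Then we convert those maps into covers of bounded multiplicity. Consequently, a group acting metrically properly and coboundedly on a Busemann space, or on any space with a convex bicombing, has finite asymptotic dimension. CAT(0) groups and Helly groups are special cases.
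\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Asymptotic dimension was introduced by Gromov \cite{Gr} as a large scale analog of covering dimension; see \cite{BD} for a survey. One has $\asdim X\le N$ if for each $s>0$ there is a uniformly bounded cover of $X$ such that every ball of radius $s$ meets at most $N+1$ of its members. A long-standing question is whether nonpositive curvature forces the asymptotic dimension of a group to be finite. For CAT(0) groups this is Question 5.1 of \cite{NR}, and it is recorded as open in \cite{BCGO}, where it is asked even for $2$-dimensional complexes.

We treat the question for a much weaker form of nonpositive curvature (see \cite{La}, \cite{DL}). A {\it conical bicombing} on $X$ is a map $\sigma:X\times X\times[0,1]\to X$ such that $\sigma(x,y,\cdot)$ is a constant speed geodesic from $x$ to $y$ and
\begin{equation}\label{conical}
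d(\sigma(x,y,t),\sigma(x',y',t))\le (1-t)\,d(x,x')+t\,d(y,y').
\end{equation}
CAT(0) spaces, Busemann spaces, spaces with convex bicombings, and injective spaces all have one. The class is closed under $l_p$-products, $1$-Lipschitz retracts, and ultralimits.

Hilbert space shows that some finiteness assumption is needed. We say $X$ has {\it bounded geometry} if there are $r_0>0$ and $Z\subset X$ such that every point of $X$ is within $r_0$ of a point of $Z$ and $\sup_x|Z\cap B(x,r)|<\infty$ for all $r$. All balls in this paper are closed.

Finite asymptotic dimension is known for several nonpositively curved spaces with additional structure. They include hyperbolic groups \cite{Gr}, homogeneous or pinched negatively curved Hadamard manifolds \cite{LS}, buildings \cite{DS}, finite-dimensional CAT(0) cube complexes \cite{Wr}, and hierarchically hyperbolic groups \cite{BHS}. J\o rgensen and Lang \cite{JL} proved it for $3$-dimensional Hadamard manifolds, and Papasoglu and Swenson \cite{PS} for proper metric $3$-manifolds with a convex bicombing. For arbitrary CAT(0) groups the closest result we know is in the recent preprint \cite{Iso}, which establishes the weaker Property A.

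Our main result is Theorem \ref{Main}: {\it every metric space of bounded geometry with a conical bicombing has finite asymptotic dimension.} The bound depends only on $\sup_x|Z\cap B(x,3r_0)|$. The bicombing is not assumed to be reversible, consistent, or invariant under isometries.

Besides standard facts on Lipschitz maps, degree, and ultralimits, we need two known results. The first goes back to Es-Sahib--Heinich, Navas, and Descombes; see Theorem 2.6 of \cite{Ba}.

\begin{Thm}\label{Barycenter}
If $X$ is complete and has a conical bicombing, then each finitely supported probability measure $\mu$ on $X$ has a barycenter $b(\mu)\in X$ so that $b(\delta_x)=x$ and $b$ is $1$-Lipschitz for the $1$-Wasserstein distance.
\end{Thm}

The second is Theorem 2 of Kirchheim \cite{Ki}.

\begin{Thm}\label{Kirchheim}
If $P$ is a Lipschitz map from $[0,1]^k$ to a metric space, then for almost every $s_0$ there is a seminorm $\|\cdot\|$ on $\RR^k$ such that
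$$d(P(s),P(s'))=\|s-s'\|+o(|s-s_0|+|s'-s_0|).$$
\end{Thm}

In Section~\ref{SecRandom} we construct slowly varying random partitions. In Section~\ref{SecCones} we show that a nondegenerate Lipschitz cube either has a nondegenerate cone or has a point close to all nearby cubes. The first possibility can be repeated only a bounded number of times, and in Section~\ref{SecCollapse} that gives random maps collapsing large configurations. In Section~\ref{SecCovers} we remove the randomness and transfer the multiplicity bound at scale $1$ to an arbitrary scale by dilating sets about their own centers. Section~\ref{SecMain} contains the main theorem and its consequences.

\section{Random maps and partitions of unity}\label{SecRandom}

In Sections \ref{SecRandom}--\ref{SecCovers}, $X$ is a nonempty complete space of bounded geometry with a conical bicombing $\sigma$, and $Z$ is as above with $r_0=1$. Fix an integer $n$ such that
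$$|Z\cap B(x,2)|\le n\quad\text{for all }x\in X.$$
For each $x$ pick $[x]\in Z\cap B(x,1)$. An {\it $r$-coloring} of $Z$ is a function $\chi:Z\to\{1,\ldots,M\}$, $M<\infty$, that takes different values at any two distinct points within distance $r$. Bounded geometry gives one for every $r$.

A {\it random map} on $X$ is a map depending on a point of a probability space so that its restriction to any bounded subset of $X$ takes finitely many values, each on a measurable set. Ordinary maps are a special case.

\begin{Def}\label{Defect}
A random map $G:X\to X$ has {\it defect at most $e$} if $d(G(x),x)$ is bounded by a constant and
$$\Delta_G(x,y):=\big(d(G(x),G(y))-d(x,y)\big)_+$$
satisfies $\EE\Delta_G(x,y)\le e\,(1+d(x,y))$ for all $x,y\in X$.
\end{Def}

Notice that bounded displacement is part of the definition, and continuity is not. By subdividing a geodesic, it suffices to check $\EE\Delta_G(x,y)\le e$ when $d(x,y)\le1$. If $G$ has defect at most $e$ and an ordinary map $F$ has defect at most $e'$, then $G\circ F$ has defect at most $(1+e)(1+e')-1$. That is at most $3e$ if $e'\le e\le1$.

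For $p\in X$ let $\xi_p\in l_2(Z)$ be the unit vector proportional to $z\mapsto(2-d(p,z))_+$. The latter vector has norm at least $1$ and at most $n$ nonzero entries. The projection onto the unit ball is $1$-Lipschitz, so
\begin{equation}\label{xi}
\|\xi_p-\xi_q\|_2^2\le 2n\,d(p,q)^2,\qquad \langle\xi_p,\xi_q\rangle\ge1-n\,d(p,q)^2.
\end{equation}
The functions $p\mapsto\xi_p(z)^2$ form a partition of unity on $X$.

The next proposition is the form of Property A that we need (cf.\ \cite{Iso} for cocompact CAT(0) spaces). Its proof multiplies Hellinger affinities, as Kakutani \cite{Ka} does, and ends with correlated sampling as in \cite{KT}.

\begin{Prop}\label{Partition}
For each $\epsilon>0$ there are $S>0$ and a random map $\pi:X\to Z$ such that $d(\pi(x),x)\le S$ for all $x$, and $\PP(\pi(x)\ne\pi(y))\le\epsilon$ if $d(x,y)\le1$.
\end{Prop}
\pf Fix $o\in Z$ and an integer $\ell\ge1$. Given $x\in X$ and an integer $T>\ell$ with $d(o,x)\le2T$, define a Markov chain $z_T,z_{T-1},\ldots,z_\ell$ in $Z$ as follows. Put $z_T=o$, and let $z_{j-1}$ have distribution $\xi_p^2$, where $p=\sigma(z_j,x,2/j)$. If $d(z_j,x)\le2j$, then
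$$d(z_{j-1},x)\le(1-2/j)\,2j+2=2(j-1).$$
Thus the distribution $\nu^x_j$ of $z_j$ is supported in $B(x,2j)$.

Given $x,y$ and large $T$, put $a_j=\sum_z\sqrt{\nu^x_j(z)\nu^y_j(z)}$. By the Cauchy--Schwarz inequality, \eqref{conical}, and \eqref{xi},
$$a_{j-1}\ge\sum_z\sqrt{\nu^x_j(z)\nu^y_j(z)}\,\langle\xi_{\sigma(z,x,2/j)},\xi_{\sigma(z,y,2/j)}\rangle\ge a_j-\frac{4n\,d(x,y)^2}{j^2}.$$
Since $a_T=1$, we get $a_\ell\ge1-4n\,d(x,y)^2/\ell$ and
$$\|\nu^x_\ell-\nu^y_\ell\|_1\le2\sqrt{2-2a_\ell}\le6\,d(x,y)\sqrt{n/\ell}.$$
Let $T\to\infty$ along a nonprincipal ultrafilter. The limits $\mu_x$ of $\nu_\ell^x$ are probability measures on the finite sets $Z\cap B(x,2\ell)$ and satisfy the same inequality.

Take independent exponential variables $E_z$, $z\in Z$, of mean $1$. Let $\pi(x)$ be the point of the support of $\mu_{[x]}$ minimizing $E_z/\mu_{[x]}(z)$. Then $d(\pi(x),x)\le S:=2\ell+1$. If $\mu=\mu_{[x]}$, $\mu'=\mu_{[y]}$, and $z$ lies in both supports, then
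$$\PP(\pi(x)=\pi(y)=z)=\Big(\sum_w\max\Big(\frac{\mu(w)}{\mu(z)},\frac{\mu'(w)}{\mu'(z)}\Big)\Big)^{-1}\ge\frac{\min(\mu(z),\mu'(z))}{\sum_w\max(\mu(w),\mu'(w))}.$$
Summing over $z$ gives $\PP(\pi(x)\ne\pi(y))\le\|\mu-\mu'\|_1$. For $d(x,y)\le1$ that is at most $18\sqrt{n/\ell}$, so a large $\ell$ works.
\done

\section{Jacobians and cones over cubes}\label{SecCones}

A {\it box} is a product of compact intervals with the $l_1$-metric. For a box $Q\subset\RR^k$, a metric space $Y$, and a Lipschitz map $P:Q\to Y$, put
$$J(P)=\sup_\Phi\Big|\int_Q\det D(\Phi\circ P)\Big|,$$
where $\Phi:Y\to\RR^k$ runs over maps with $1$-Lipschitz coordinates. For $k=0$ put $J(P)=1$. Such integrals come from the theory of metric currents \cite{AK}, but we need only their elementary properties.

Clearly, $J$ is subadditive under subdivisions of $Q$ into boxes and is not changed by affine reparametrizations of the intervals. Also, $J(g\circ P)\le J(P)$ if $g$ is $1$-Lipschitz, and
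\begin{equation}\label{Jbound}
J(P)\le k!\,L^k\vol(Q)\quad\text{if $P$ is $L$-Lipschitz.}
\end{equation}
If $k\ge1$ and the coordinates of $f,f':Q\to\RR^k$ are $L$-Lipschitz and differ by at most $\delta$, then
\begin{equation}\label{Stokes}
\Big|\int_Q\det Df-\int_Q\det Df'\Big|\le C\delta L^{k-1},
\end{equation}
where $C$ depends only on $k$ and an upper bound for the sides of $Q$. To see that, replace the coordinates one at a time and apply Stokes' theorem to smooth approximations.

\begin{Lem}\label{Continuity}
Suppose $k\ge 1$, the maps $P:Q\to Y$ and $P':Q\to Y'$ are $L$-Lipschitz, and $|d(P(s),P(s'))-d(P'(s),P'(s'))|\le\delta$ for all $s,s'$. Then $|J(P)-J(P')|\le C\delta L^{k-1}$.
\end{Lem}
\pf Given $\Phi$ on $Y$, put $\Phi_i'(y)=\inf_s\big(\Phi_i(P(s))+d(y,P'(s))\big)$. These functions are $1$-Lipschitz and $|\Phi'_i\circ P'-\Phi_i\circ P|\le\delta$. Use \eqref{Stokes} and symmetry.
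\done

In particular, $J$ is continuous under ultralimits of uniformly Lipschitz maps on a fixed box.

By a {\it $(k,r)$-cube} we mean an $r$-Lipschitz map defined on $[0,1]^k$. The distance $d(P,P')$ between cubes is the supremum distance.

\begin{Lem}\label{Rank}
There is $C_n$ such that $J(P)\le C_nr^{n-1}$ for every $(n,r)$-cube $P$ in $X$.
\end{Lem}
\pf Given $\Phi$, put $\Phi'(p)=\sum_z\xi_p(z)^2\Phi(z)$. The coordinates of $\Phi'$ are within $2$ of those of $\Phi$. If $d(p,q)\le1$, then
$$|\Phi'_i(p)-\Phi'_i(q)|\le\sum_z|\xi_p(z)^2-\xi_q(z)^2|\,|\Phi_i(z)-\Phi_i(p)|\le6\sqrt{2n}\,d(p,q).$$
As $X$ is geodesic, $\Phi'_i$ is $6\sqrt{2n}$-Lipschitz. The image of $\Phi'$ lies in countably many simplices of dimension less than $n$, so $\det D(\Phi'\circ P)=0$ almost everywhere. Use \eqref{Stokes}.
\done

In the rest of this section $Y$ is any metric space with a conical bicombing $\tau$. The {\it cone} over $P:Q\to Y$ with vertex $z\in Y$ is the map
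$$(s,t)\mapsto\tau(P(s),z,t),\qquad(s,t)\in Q\times[0,1/2].$$
Let $K(P,z)$ be the supremum of $J$ over restrictions of the cone to boxes. If $P$ is $L$-Lipschitz and $\im P\subset B(z,L)$, then the cone is $L$-Lipschitz.

The next proposition is a relative of the stability of top-dimensional quasiflats (cf.\ \cite{KL}, \cite{HKS}). Its hypothesis concerns only cones over the given flat.

\begin{Prop}\label{Flat}
Suppose a normed space $V=(\RR^k,\|\cdot\|)$, $k\ge1$, is isometrically contained in $Y$, and $K(P,z)=0$ whenever $P$ is the inclusion of a box of $V$ and $z\in Y$. If $P':V\to Y$ is continuous and $d(v,P'(v))\le10$ for all $v$, then $\dist(0,\im P')<1/4$.
\end{Prop}
\pf Extending the coordinate functions gives a $C$-Lipschitz retraction $\Psi:Y\to V$ for some $C$. Let $Q=[-1,1]^k$. First we show that, for each $z\in Y$,
\begin{equation}\label{tangent}
\vol\{p\in Q\mid\tau(p,z,t)\notin V\}\to0\quad\text{as }t\to0.
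\end{equation}
Pick $\lambda$ so that $\|\Psi(\tau(v,z,t'))-v\|_\infty<\lambda t$ for $v\in Q$, $t>0$, and $0\le t'\le t$. For small $t$ put $g=\tau(\cdot,z,t)$ and $Q_t=(1-\lambda t)Q$.

Suppose some $w\in Q_t$ is at distance $h>0$ from $g(Q)$. On $B=Q\times[0,t]$ consider
$$f(v,t')=\big(\Psi(\tau(v,z,t')),\,\dist(\tau(v,z,t'),g(Q))\big),\qquad f_0(v,t')=(v,h-ht'/t).$$
The linear homotopy from $f$ to $f_0$ avoids $(w,h/2)$ on $\partial B$. Indeed, for $v\in\partial Q$ its first component stays outside $Q_t$. For $t'=t$ its last component is $0$. For $t'=0$ its first component is $v$, and if $v=w$ the last one is $h$. Thus $f$ has degree $\pm1$ over a small cube $B'$ centered at $(w,h/2)$ and missing $f(\partial B)$. The composition of $f$ with the nearest point retraction onto $B'$ has Jacobian integral $\pm\vol(B')\ne0$, contrary to the hypothesis.

So $Q_t\subset g(Q)$. The map $g$ is $1$-Lipschitz from $Q\cap g^{-1}(V)$ to $V$, so it does not increase the $k$-dimensional Hausdorff measure of $V$, which is a multiple of volume. Hence $\vol(Q\cap g^{-1}(V))\ge\vol(Q_t)$. That proves \eqref{tangent}.

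Now suppose $\dist(0,\im P')\ge1/4$. On the ball $D=\{\|v\|\le21\}$ define
$$P''(v)=\tau\big(P'(v),v,(\|v\|-20)_+\big).$$
Then $P''$ is the identity on $\partial D$ and $\dist(0,\im P'')\ge1/4$. Choose a finite $\frac1{16(C+1)}$-dense subset of $\im P''$. By \eqref{tangent} there are $t>0$ and $p\in V$, $\|p\|<1/8$, such that $\tau(p,z,t)\in V$ for all $z$ in that subset. By \eqref{conical}, $\tau(p,P''(v),t)$ is within $\frac t{16(C+1)}$ of $V$ for all $v\in D$. Therefore it is within $t/16$ of
$$\phi(v):=\Psi(\tau(p,P''(v),t)).$$
Since $d(p,\tau(p,P''(v),t))\ge t/8$, the continuous map $\phi:D\to V$ omits $p$. For $v\in\partial D$,
$$\|\phi(v)-v\|\le(1-t)\|p-v\|+t/16<\|p-v\|,$$
so the segment from $v$ to $\phi(v)$ misses $p$. Hence $\phi$ has degree $1$ over $p$, a contradiction.
\done

\begin{Def}
A $(k,r)$-cube $P$ in $Y$ is {\it $R$-stable at $s$} if $\dist(P(s),\im P')\le R/4$ for every $(k,r)$-cube $P'$ in $Y$ with $d(P,P')\le10R$. It is {\it $N$-rigid} if it is $2^{-i}r$-stable at $s$ for some integer $0\le i\le N$ and some $s\in2^{-N}\ZZ^k\cap[0,1]^k$.
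\end{Def}

Notice that these notions do not involve the bicombing.

\begin{Prop}\label{Dichotomy}
For $k\ge0$ and $c>0$ there is an integer $N=N(k,c)\ge1$, independent of $Y$ and $\tau$, with the following property. If a $(k,r)$-cube $P$ in $Y$ has $J(P)\ge cr^k$ and is not $N$-rigid, then $K(P,z)\ge r^{k+1}/N$ for some $z$ with $\dist(z,\im P)\le r$.
\end{Prop}
\pf We may assume $r=1$. If $k=0$ and $P$ is not $1$-stable, there is a point $z$ at distance $1/4$ from $P$. It has $K(P,z)=1/8$, so $N=8$ works.

Let $k\ge1$ and suppose there is a counterexample for each $N$. Their ultralimit is a $(k,1)$-cube $P$ in a space $Y$ with a conical bicombing. By \ref{Continuity}, $J(P)\ge c$, and $K(P,z)=0$ whenever $\dist(z,\im P)<1$. Also, for each $i\ge0$ and each dyadic $s\in[0,1]^k$ there is a $(k,1)$-cube $P_{s,i}$ with
$$d(P,P_{s,i})\le10\cdot2^{-i},\qquad\dist(P(s),\im P_{s,i})\ge2^{-i}/4.$$

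Since $J(P)>0$, there is $\Phi$ such that $D(\Phi\circ P)$ is invertible on a set of positive measure. Pick an interior point $s_0$ of $[0,1]^k$ in that set at which \ref{Kirchheim} applies. The seminorm at $s_0$ is then a norm. Choose dyadic points $s_i$ with $2^i|s_i-s_0|\to0$, and take an ultralimit of the spaces $(Y,2^id)$ based at $P(s_0)$.

The maps $v\mapsto P(s_0+2^{-i}v)$ converge to an isometric embedding of a normed space $V$. By \ref{Continuity} it satisfies the hypothesis on cones in \ref{Flat}. The maps $v\mapsto P_{s_i,i}(s_0+2^{-i}v)$ converge to a Lipschitz map $P'$ on $V$ with $d(v,P'(v))\le10$ and $\dist(0,\im P')\ge1/4$. That contradicts \ref{Flat}.
\done

\section{Collapsing maps}\label{SecCollapse}

We now attach a random cube to every point of $X$ and raise its dimension until it becomes rigid. A {\it $(k,r)$-family} is a random map $G$ from $X$ to the space of $(k,r)$-cubes in $X$. Its defect is defined as in \ref{Defect}, with $x$ regarded as a constant cube.

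A cone over $G(x)$ depends on the choice of a vertex, and that choice has to change from place to place. To keep the defect small we use only a tiny initial part of the cone. The point of the next lemma is that this part is still nondegenerate with definite probability.

\begin{Lem}\label{Step}
Let $k\ge0$, $c>0$, $N=N(k,c)$, and
$$c'=\frac1{4N(k+3)^{k+1}},\qquad b=\frac{c'}{(k+1)!}.$$
Given $r',e',\gamma>0$, for arbitrarily large $r$ there is $e>0$ with the following property. For each $(k,r)$-family $G$ of defect at most $e$ there is a $(k+1,r')$-family $G'$ of defect at most $e'$ such that, for all $x\in X$,
$$\PP\big(J(G'(x))\ge c'(r')^{k+1}\big)\ge b\cdot\Big(\PP\big(J(G(x))\ge cr^k,\ G(x)\text{ is not $N$-rigid}\big)-\gamma\Big).$$
\end{Lem}
\pf Take $\pi$ and $S$ from \ref{Partition} for $\epsilon=e'/(4r')$, with $\pi$ independent of $G$. Let $M\ge2$ be a large integer and put $r=Mr'/(k+3)$. We assume $r\ge S+1$.

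Define an auxiliary bicombing $\tau$ by taking steps of relative length $1/M$. Let $g_z=\sigma(\cdot,z,1/M)$. For $t\in[0,1]$ and integers $j\ge0$ put
\begin{equation}\label{tau}
\tau(p,z,\theta)=g_z^j(\sigma(p,z,t/M)),\quad\text{where }1-\theta=(1-1/M)^j(1-t/M),
\end{equation}
and put $\tau(p,z,1)=z$. The map $g_z$ is $(1-1/M)$-Lipschitz. Hence $\tau(p,z,\cdot)$ is a $d(p,z)$-Lipschitz path from $p$ to $z$, that is, a constant speed geodesic. Iterating \eqref{conical} shows that $\tau$ is conical. In this proof cones and $K$ refer to $\tau$.

For each $(k,r)$-cube $P$ choose $z(P)$ within $2r$ of $\im P$ that maximizes $K(P,\cdot)$ among such points up to an error of $r^{k+1}/(8N)$. Call $x$ {\it attached} if $d(G(x),G(\pi(x)))\le S+1$. By independence and Markov's inequality, $x$ fails to be attached with probability at most $e(1+S)$.

Choose $a\in\{0,\ldots,M-1\}^k$ uniformly and independently of $G$ and $\pi$. For $(s,t)\in[0,1]^k\times[0,1]$ put
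$$G'(x)(s,t)=\sigma\Big(G(x)\Big(\frac{a+s}M\Big),\,z,\,\frac tM\Big),\qquad z=z(G(\pi(x))),$$
if $x$ is attached. Otherwise put $G'(x)(s,t)=G(x)(\frac{a+s}M)$. If $x$ is attached, then $\im G(x)\subset B(z,(k+3)r)$. So $G'$ is a $(k+1,r')$-family, and it has bounded displacement.

Let $d(x,y)\le1$. If $\pi(x)=\pi(y)$ and both points are attached, then $\Delta_{G'}(x,y)\le\Delta_G(x,y)$. In any case $\Delta_{G'}(x,y)\le\Delta_G(x,y)+2r'$. Thus
$$\EE\Delta_{G'}(x,y)\le2e+2r'\big(\epsilon+2e(1+S)\big).$$
Choose $e$ so small that this is at most $e'$ and $e(1+S)\le\gamma$.

Now fix $G$ and $\pi$. Suppose $x$ is attached, and $P=G(x)$ has $J(P)\ge cr^k$ and is not $N$-rigid. Write $J_a$ for the value of $J(G'(x))$ corresponding to $a$. It remains to show that $J_a\ge c'(r')^{k+1}$ for a fraction at least $b$ of all $a$.

By \ref{Dichotomy} there is $z_0$ within $r$ of $\im P$ with $K(P,z_0)\ge r^{k+1}/N$. It lies within $2r$ of $\im G(\pi(x))$. For either vertex $z_0$ or $z$, the cones over $P$ and over $G(\pi(x))$ are $(k+3)r$-Lipschitz and within $S+1$ of each other. By \ref{Continuity} their values of $K$ differ by at most $r^{k+1}/(16N)$ if $M$ is large. The choice of $z$ gives $K(P,z)\ge3r^{k+1}/(4N)$. Pick a box $B$ on which the cone over $P$ with vertex $z$ has $J\ge5r^{k+1}/(8N)$.

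Subdivide $B$ by the cells
$$\frac{a+[0,1]^k}M\times[\theta_j,\theta_{j+1}],\qquad\theta_j=1-(1-1/M)^j.$$
Only $j<M$ occur, as $\theta_M>1/2$. All sides of the cells are at most $1/M$, so the cells not contained in $B$ meet $B$ in total volume at most $2(k+1)/M$. By \eqref{Jbound} they contribute at most $r^{k+1}/(8N)$ if $M$ is large.

By \eqref{tau}, the cone on the cell with indices $a,j$ is a reparametrization of $g_z^j\circ G'(x)$. So it has $J\le J_a$. Therefore $M\sum_aJ_a\ge r^{k+1}/(2N)$, and the average of $J_a$ is at least
$$\frac1{2N}\Big(\frac rM\Big)^{k+1}=2c'(r')^{k+1}.$$
Since $J_a\le(k+1)!\,(r')^{k+1}$ for all $a$, the required fraction is at least $b$.
\done

\begin{Def}
A random map $H:X\to X$ {\it $(m,\alpha)$-collapses $A\subset X$ at scale $R$} if for all $x\in X$ and $y_1,\ldots,y_m\in A\cap B(x,9R)$,
$$\PP\big(d(H(y_i),H(y_j))\le R\text{ for some }i\ne j\big)\ge\alpha.$$
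\end{Def}

The functions $\epsilon_j$ below express that the defect of $H_j$ may be prescribed after the scales $R_j,\ldots,R_q$ are known.

\begin{Prop}\label{Collapse}
There are integers $q,m$ and $\alpha>0$, depending only on $n$, with the following property. Given $R_*\ge2$ and functions $\epsilon_j:[2,\infty)^{q-j+1}\to(0,\infty)$, $1\le j\le q$, there are scales $R_j\ge R_*$, a cover $X=A_1\cup\cdots\cup A_q$, and random maps $H_j$ such that $H_j$ has defect at most $\epsilon_j(R_j,\ldots,R_q)$ and $(m,\alpha)$-collapses $A_j$ at scale $R_j$.
\end{Prop}
\pf Put $c_0=\alpha_0=1$. For $0\le k<n$ let $N_k$, $c_{k+1}$, $b_k$ be the constants $N$, $c'$, $b$ of \ref{Step} for $k$ and $c_k$, and put $\alpha_{k+1}=b_k\alpha_k/4$. List all triples $(k,s,i)$ with
$$0\le k<n,\qquad s\in2^{-N_k}\ZZ^k\cap[0,1]^k,\qquad0\le i\le N_k$$
as $j=1,\ldots,q$ so that $k$ is nondecreasing. Choose an integer $D$ such that, for all $k<n$, the cube $[0,1]^k$ is a union of $D$ sets of diameter at most $2^{-N_k-1}$. Put
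$$\beta=\alpha_n/q,\qquad m=\lceil2D/\beta\rceil,\qquad\alpha=\beta/4.$$

We choose $r_k$ and $e_k$ by downward induction. Let $e_n=1$ and $r_n>C_n/c_n$, where $C_n$ is from \ref{Rank}. Given $r_{k+1}$ and $e_{k+1}$, apply \ref{Step} with $\gamma=\alpha_k/4$ to get $r_k\ge2^{N_k}R_*$ and $e_k$. For $j=(k,s,i)$ put $R_j=2^{-i}r_k$. For each such $j$ the scales $R_j,\ldots,R_q$ are now defined, and we decrease $e_k$ so that
$$e_k\le\epsilon_j(R_j,\ldots,R_q),\qquad m\,e_k(1+9R_j)/R_j\le\beta/4.$$
Starting from $G_0(x)=x$, \ref{Step} produces $(k,r_k)$-families $G_k$ of defect at most $e_k$ for all $k\le n$. For $j=(k,s,i)$ put
$$H_j(x)=G_k(x)(s),\qquad A_j=\{x\mid\PP(G_k(x)\text{ is $R_j$-stable at }s)\ge\beta\}.$$
Then $H_j$ has the required defect.

Suppose $x$ lies in no $A_j$. Then, for each $k<n$, the cube $G_k(x)$ is $N_k$-rigid with probability less than $q\beta\le\alpha_k/2$. Let $p_k=\PP(J(G_k(x))\ge c_kr_k^k)$. We have $p_0=1$ and $p_{k+1}\ge b_k(p_k-3\alpha_k/4)$, so $p_k\ge\alpha_k$ for all $k\le n$. However, $p_n=0$ by \ref{Rank}. Thus the sets $A_j$ cover $X$.

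Let $j=(k,s,i)$ and $y_1,\ldots,y_m\in A_j\cap B(x,9R_j)$. The number of indices $l$ such that $G_k(y_l)$ is $R_j$-stable at $s$ has expectation at least $\beta m$. So it exceeds $D$ with probability at least $\beta-D/m\ge\beta/2$. By Markov's inequality, $d(G_k(y_l),G_k(x))\le10R_j$ for all $l$, except with probability at most $\beta/4$. When both events occur, $D+1$ of the points $H_j(y_l)$ lie within $R_j/4$ of $\im G_k(x)$. That image is a union of $D$ sets of diameter at most $R_j/2$, so two of those points are within $R_j$ of each other.
\done

\section{Dilations and covers of bounded multiplicity}\label{SecCovers}

Fix $m$ and $\alpha$ as in \ref{Collapse}. In this section maps are ordinary unless they are called random. We begin with an approximate version of the resolvent of a nonexpansive map, a classical device of fixed point theory \cite{Br}.

\begin{Lem}\label{Resolvent}
For $0<\eta<1$ and $\delta>0$ there is $e>0$ with the following property. If $g:X\to X$ has defect at most $e$, then there is $f:X\to X$ of defect at most $\delta$ such that
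$$d\big(f(y),\sigma(g(f(y)),y,\eta)\big)\le\delta\quad\text{for all }y\in X.$$
In particular,
\begin{equation}\label{proper}
d(f(x),f(y))\le d(g(f(x)),g(f(y)))+\eta\,d(x,y)+2\delta.
\end{equation}
\end{Lem}
\pf Assume $e\le\eta/2$. The map $T(p)=\sigma(g(p),y,\eta)$ satisfies
$$d(T(p),T(p'))\le(1-\eta/2)\,d(p,p')+e.$$
Hence $\limsup_jd(T^j(y),T^{j+1}(y))\le2e/\eta$, and we may pick $f(y)$ moved by $T$ at most $\delta_0:=3e/\eta$. If $g$ moves points by at most $\ell$, then $d(f(y),y)\le\delta_0+(1-\eta)(\ell+d(f(y),y))$. So $f$ has bounded displacement.

By \eqref{conical}, the number $u=d(f(x),f(y))$ satisfies
$$u\le(1-\eta)u+e(1+u)+\eta\,d(x,y)+2\delta_0.$$
Therefore $1+u\le\frac{\eta+2\delta_0}{\eta-e}(1+d(x,y))$, and any sufficiently small $e$ works. Inequality \eqref{proper} follows from \eqref{conical}.
\done

By \eqref{proper}, $g$ hardly contracts nearby points of the image of $f$. If $g$ is the average of a collapsing map, that leaves no room for large separated configurations.

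\begin{Lem}\label{Thin}
For $R,L,e'>0$ there is $e>0$ with the following property. Suppose a random map $H$ $(m,\alpha)$-collapses $A$ at scale $R$, and both $H$ and $F:X\to X$ have defect at most $e$. Then there is $f:X\to X$ of defect at most $e'$ such that none of the sets
$$f(B(x,L))\cap B(f(x),8R)\cap F^{-1}(A),\qquad x\in X,$$
contains $m$ points at pairwise distances at least $2R$.
\end{Lem}
\pf Choose $\eta<1$ and $\delta\le e'$ with $m^2(2\eta L+3\delta)<\alpha R$. For small $e$ the map $F$ sends each ball $B(p,8R)$ into $B(F(p),9R)$, and $H'=H\circ F$ has defect at most $3e$. We also require $3e(1+16R)\le\delta$.

Let $g(p)$ be the barycenter of the distribution of $H'(p)$. By \ref{Barycenter}, $g$ has bounded displacement and $d(g(p),g(p'))\le\EE\,d(H'(p),H'(p'))$. So $g$ has defect at most $3e$. If $e$ is small, \ref{Resolvent} gives $f$.

Suppose $p_1,\ldots,p_m$ lie in the displayed set and are pairwise at least $2R$ apart. Put
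$$D_{ij}=d(p_i,p_j)-d(H'(p_i),H'(p_j)).$$
By \eqref{proper}, $\EE D_{ij}\le2\eta L+2\delta$. The negative part of $D_{ij}$ is $\Delta_{H'}(p_i,p_j)$, whose expectation is at most $\delta$. Hence $\EE\sum_{i<j}(D_{ij})_+<\alpha R$. On the other hand, the points $F(p_i)$ lie in $A\cap B(F(f(x)),9R)$. So with probability at least $\alpha$ some $D_{ij}$ is at least $R$, a contradiction.
\done

Say a set {\it splits} a ball if the ball meets both the set and its complement. The next lemma puts an arbitrary family of sets indexed by $Z$ in local general position. We pull the set indexed by $z$ back by a contraction toward a point near $z$. Sets pulled back by the same contraction become unions of cells of one partition of bounded multiplicity. We then thicken them by different amounts, in the spirit of Ostrand \cite{Os}.

\begin{Lem}\label{Position}
Let $W\ge1$, $\rho=2W+3$, and $0<e'\le1$. There is $e>0$ with the following property. For each $f:X\to X$ of defect at most $e$ and each family $\{O_z\}_{z\in Z}$ of subsets of $X$, there are a map $u:X\to X$ and a family $\{U_z\}_{z\in Z}$ of subsets of $X$ such that:
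\begin{itemize}
\item[a.] The map $h=f\circ u$ has defect at most $e'$.
\item[b.] If $z\in Z\cap B(h(y),W)$ and $B(u(y),\rho)$ is contained in (respectively, disjoint from) $O_z$, then $B(y,\rho)$ is contained in (respectively, disjoint from) $U_z$.
\item[c.] For all $p\in Z$ and $y\in X$, there are at most $n$ points $z\in Z\cap B(p,W)$ such that $U_z$ splits $B(y,\rho)$.
\end{itemize}
\end{Lem}
\pf Fix a $2W$-coloring $\chi:Z\to\{1,\ldots,M\}$. Put $r_z=3\rho\chi(z)$ and $\eta=\frac1{3\rho(M+1)}$, so that $r_z+\rho<1/\eta$.

Let $h_0=f$. Given $h_{i-1}$, use \ref{Resolvent} to get a map $f_i$ such that $h_i:=h_{i-1}\circ f_i$ satisfies
\begin{equation}\label{fixed}
d\big(f_i(y),\sigma(h_i(y),y,\eta)\big)\le1.
\end{equation}
By \ref{Resolvent} the defect of $h_i$ can be made as small as we wish if that of $h_{i-1}$ is small enough. So for small $e$ we can carry out $M$ steps, and (a) holds with $u=f_1\circ\cdots\circ f_M$ and $h=h_M$.

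For $1\le i\le M$ and $z\in Z$, let $p_i(z)$ be the point of color $i$ in $B(z,W)$ if there is one. It is then unique. Otherwise let $p_i(z)=z$. Starting from $O_z^0=O_z$, define
$$Q_z^i=\{y\mid[\sigma(p_i(z),y,\eta)]\in O_z^{i-1}\},\qquad O_z^i=\{y\mid\dist(y,Q^i_z)\le r_z\},$$
where the distance to the empty set is infinite. Put $U_z=O_z^M$. We use the following observation.

\begin{itemize}
\item[$(*)$] If $d(w,\sigma(p_i(z),y,\eta))\le2W+1$ and $B(w,\rho)$ is contained in (respectively, disjoint from) $O_z^{i-1}$, then $B(y,\rho)$ is contained in (respectively, disjoint from) $O_z^i$.
\end{itemize}
Indeed, $[\sigma(p_i(z),y',\eta)]\in B(w,\rho)$ for all $y'\in B(y,1/\eta)$. So $B(y,1/\eta)$ is contained in (respectively, disjoint from) $Q_z^i$, and $r_z+\rho<1/\eta$.

If $z\in B(h_i(y),W)$, then $d(p_i(z),h_i(y))\le2W$. By \eqref{fixed} and \eqref{conical}, $(*)$ applies with $w=f_i(y)$. Since $h_i(y)=h_{i-1}(f_i(y))$, (b) follows by induction on $i$.

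To prove (c), fix $p\in Z$. We show by induction on $i\ge\chi(p)$ that every $\rho$-ball is split by $O_z^i$ for at most $n$ points $z\in Z\cap B(p,W)$.

Case 1: $i=\chi(p)$. Now $p_i(z)=p$ for all these $z$, so each $Q_z^i$ is a union of fibers of the single map $y'\mapsto[\sigma(p,y',\eta)]$. That map sends $B(y,1/\eta)$ into $Z\cap B(\sigma(p,y,\eta),2)$, so at most $n$ fibers meet $B(y,1/\eta)$. Hence the numbers $\dist(y,Q_z^i)$ take at most $n$ values smaller than $1/\eta$. If $O_z^i$ splits $B(y,\rho)$, then $\dist(y,Q_z^i)\in[r_z-\rho,r_z+\rho]$. Points of $Z\cap B(p,W)$ have distinct colors, so these intervals are pairwise disjoint. Thus there are at most $n$ such $z$.

Case 2: $i>\chi(p)$. Now $d(p,p_i(z))\le2W$, so $(*)$ applies to all these $z$ with the same point $w=\sigma(p,y,\eta)$. If $O_z^i$ splits $B(y,\rho)$, then $O_z^{i-1}$ splits $B(w,\rho)$. Use the inductive assumption.
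\done

We finish by selecting a net greedily among sets in general position. The same order of steps appears in the construction of long thin covers by Kasprowski and R\"uping \cite{KR}.

\begin{Prop}\label{Cover}
For $R\ge2$ and $0<e'\le1/2$ there is $e=e(R,e')>0$ with the following property. Suppose a random map $H$ $(m,\alpha)$-collapses $A$ at scale $R$, and both $H$ and $F:X\to X$ have defect at most $e$. Then there are a map $h:X\to X$ of defect at most $e'$ and a uniformly bounded cover of $A'=(F\circ h)^{-1}(A)$ such that each ball $B(y,R)$, $y\in A'$, meets at most $2^nm$ of its members.
\end{Prop}
\pf Fix a $3R$-coloring of $Z$ with $M$ colors. For $T\subset Z$ define $I(T)\subset T$ by induction on color: a point of $T$ belongs to $I(T)$ if and only if no point of $I(T)$ of smaller color lies within $3R$ of it. Distinct points of $I(T)$ are more than $3R$ apart, and every point of $T$ is within $3R$ of a point of $I(T)$. Whether $z\in I(T)$ depends only on $T\cap B(z,3RM)$.

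Put $W=3RM+6R$ and $\rho=2W+3$. For small $e$, \ref{Thin} with $L=2\rho$ gives a map $f$ whose defect is small enough for \ref{Position}. Apply \ref{Position} to the sets
$$O_z=\{x\mid f(B(x,\rho))\cap F^{-1}(A)\cap B(z,1)\ne\emptyset\}$$
to get $u$, $h=f\circ u$, and $\{U_z\}$. Put $T(y)=\{z\mid y\in U_z\}$.

If $y\in A'$, then $f(u(y))\in F^{-1}(A)$, so $B(u(y),\rho)\subset O_{[h(y)]}$. By \ref{Position}(b), $[h(y)]\in T(y)$. Choose $\kappa(y)\in I(T(y))$ within $3R$ of $[h(y)]$. The map $\kappa:A'\to Z$ has bounded displacement, so its fibers form a uniformly bounded cover of $A'$.

Fix $y\in A'$, and put $x=u(y)$ and $p=[h(y)]$. If $y'\in A'\cap B(y,R)$, then $d(h(y),h(y'))\le2R$. Hence $d(\kappa(y'),p)\le5R+2\le6R$, and $\kappa(y')$ belongs to
$$I(T(y'))\cap B(p,6R).$$
This set is determined by $T(y')\cap B(p,W)$. Since $R\le\rho$, \ref{Position}(c) leaves at most $2^n$ possibilities for it as $y'$ varies. It remains to show that it has fewer than $m$ points.

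Let $z$ belong to it. Then $d(z,h(y))\le6R+1\le W$ and $U_z$ meets $B(y,\rho)$. By \ref{Position}(b), $O_z$ meets $B(x,\rho)$. So $z$ is within $1$ of a point of $f(B(x,2\rho))\cap F^{-1}(A)$, and that point lies in $B(f(x),8R)$. The points obtained from distinct $z$ are more than $3R-2\ge2R$ apart. By \ref{Thin} there are fewer than $m$ of them.
\done

\section{Conical bicombings and asymptotic dimension}\label{SecMain}

\begin{Thm}\label{Main}
If a metric space $X$ of bounded geometry admits a conical bicombing, then $\asdim X<\infty$. More precisely, if $Z$ and $r_0$ witness bounded geometry, then $\asdim X$ is bounded by a function of $n=\sup_x|Z\cap B(x,3r_0)|$.
\end{Thm}
\pf Rescale so that $r_0=1$ and pass to the completion, to which the bicombing extends by \eqref{conical}. The assumptions of Section~\ref{SecRandom} now hold. Take $q$, $m$, $\alpha$ from \ref{Collapse}. We show that $\asdim X<2^nmq$.

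Fix $s>0$. For arbitrary $R_1,\ldots,R_q\ge2$ define
$$\delta_q=1,\qquad\delta_{j-1}=\min\big(\delta_j/3,\ e(R_j,\delta_j/3)\big),$$
where $e(\cdot,\cdot)$ is from \ref{Cover}. Notice that $\delta_{j-1}$ is a function of $R_j,\ldots,R_q$ only. So \ref{Collapse} gives scales $R_j\ge4s+2$, a cover $X=\bigcup_jA_j$, and random maps $H_j$ of defect at most $\delta_{j-1}$ such that $H_j$ $(m,\alpha)$-collapses $A_j$ at scale $R_j$.

Let $F_0$ be the identity. Given $F_{j-1}$ of defect at most $\delta_{j-1}$, apply \ref{Cover} to $H_j$ and $F_{j-1}$. We get a map $h_j$ of defect at most $\delta_j/3$, so $F_j=F_{j-1}\circ h_j$ has defect at most $\delta_j$. We also get a uniformly bounded cover $\mathcal V_j$ of $F_j^{-1}(A_j)$ such that each $R_j$-ball centered in that set meets at most $2^nm$ of its members.

Put $E_j=h_{j+1}\circ\cdots\circ h_q$, with $E_q$ the identity. Since $\sum_i\delta_i/3\le1/2$, each $E_j$ has defect at most $\exp(1/2)-1<1$. The sets
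$$X_j=F_q^{-1}(A_j)=E_j^{-1}(F_j^{-1}(A_j))$$
cover $X$. The map $E_j$ has bounded displacement, so the sets $X_j\cap E_j^{-1}(V)$, $V\in\mathcal V_j$, form a uniformly bounded cover $\mathcal U_j$ of $X_j$.

If a ball of radius $s$ contains a point $x\in X_j$, then $E_j$ maps it into $B(E_j(x),4s+1)\subset B(E_j(x),R_j)$. So it meets at most $2^nm$ members of $\mathcal U_j$. Thus every ball of radius $s$ meets at most $2^nmq$ members of the cover $\bigcup_j\mathcal U_j$, and that number depends only on $n$.
\done

An isometric action of a group is {\it metrically proper} if each ball meets its translate by only finitely many elements of the group.

\begin{Cor}\label{Groups}
If a group $\Gamma$ acts by isometries, metrically properly and coboundedly, on a space with a conical bicombing, then $\asdim\Gamma<\infty$. In particular, that holds for groups acting geometrically on proper Busemann spaces, on proper CAT(0) spaces, or on proper spaces with a convex bicombing.
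\end{Cor}
\pf An orbit witnesses bounded geometry. By the Milnor--\v Svarc lemma $\Gamma$ is finitely generated and quasi-isometric to the space. Use \ref{Main}.
\done

A metric space is {\it coarsely injective} if and only if it is coarsely dense in its injective hull \cite{HHP}. Helly groups \cite{CCGHO} and hierarchically hyperbolic groups act metrically properly and coboundedly on such spaces (see \cite{HHP}).

\begin{Cor}
Coarsely injective spaces of bounded geometry have finite asymptotic dimension. In particular, so do Helly groups.
\end{Cor}
\pf The injective hull has bounded geometry, and it has a conical bicombing by \cite{La}. Use \ref{Main}.
\done

\begin{Cor}
A Hadamard manifold with Ricci curvature bounded below has finite asymptotic dimension.
\end{Cor}
\pf By the Bishop--Gromov inequality a maximal $1$-separated subset witnesses bounded geometry. Use \ref{Main}.
\done

The proof of \ref{Main} gives a very large bound for the dimension, and it gives no linear control of the mesh of the covers.

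\begin{Problem}
Do the groups in \ref{Groups} have finite Assouad--Nagata dimension?
\end{Problem}

Lemma \ref{Resolvent} uses the exact constants in \eqref{conical}, so the argument does not apply to coarse versions of that inequality.

\begin{Problem}
Does \ref{Main} hold for the coarsely convex spaces of Fukaya and Oguni \cite{FO}?
\end{Problem}

\end{document}
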